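\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{pr}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}
\title{Non-archimedean entire curves on the general quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
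\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We fix an algebraically closed field $K\supset\C$, complete for a non-trivial non-archimedean absolute value which is trivial on $\C$. The completed field of Puiseux series is an example. We write $\sO_K$ for the valuation ring and $k$ for the residue field.

\subsection{Entire curves and pluricanonical forms}
An \emph{entire curve} in a $K$-variety $Y$ is a non-constant analytic map $\A^{1,an}\to Y^{an}$. Such maps are much scarcer than their complex counterparts. Berkovich \cite{Be} showed that curves of positive genus have none, and Cherry \cite{Ch} showed the same for abelian varieties. Further degeneracy theorems were obtained by Cherry and Ru \cite{CR}, and by An, Cherry and Wang \cite{ACW}.

The reason for this scarcity is that a holomorphic $1$-form pulls back to zero on an entire curve. Over the complex numbers, the Green--Griffiths conjecture excludes Zariski dense entire curves only in varieties of general type. In the non-archimedean setting, a question going back to Cherry's work asks whether non-negative Kodaira dimension already excludes them.

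Some hypothesis on the reduction is needed. If $E_1,E_2$ are non-isogenous Tate curves, the diagonal map $\G_m\to E_1\times E_2$ is Zariski dense and commutes with inversion, so it induces a dense entire curve in the Kummer surface. Here $Y$ degenerates, and the curve comes from a uniformization. Neither happens for a complex variety, and we consider the question in that case.

\begin{pr}\label{pr:main}
Let $X$ be a smooth projective complex variety of non-negative Kodaira dimension. Is every entire curve in $X_K$ contained in a proper subvariety?
\end{pr}

Javanpeykar and Vezzani \cite{JV} studied such constant varieties, and proved that $X_K$ has no entire curves if $X$ receives no non-constant map from a connected algebraic group. Cherry's theorem answers Problem \ref{pr:main} positively when $X$ has a non-zero $1$-form. Neither result applies to a simply connected variety containing rational curves.

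\subsection{Results and plan of the paper}
We show in Theorem \ref{thm:main} that the answer to Problem \ref{pr:main} is positive for surfaces and negative in every dimension $n\geq 3$. In dimension three, \emph{every quintic in a dense Zariski open set} has a Zariski dense entire curve over $K$, and so does every smooth projective lift of it to $\sO_K$. For $n\geq 4$ our examples are special Calabi--Yau hypersurfaces, and we do not decide the case of a general one. We also do not treat positive residue characteristic.

The entire curves are smoothings of an infinite chain of rational curves, which maps to a nodal curve $C\subset X$. Section \ref{sec:walks} describes the first order deformations of such a chain by products of matrices. In Section \ref{sec:smoothing} we show that these deformations are unobstructed, and that Zariski density can be tested at first order. Section \ref{sec:plane} computes the matrices when $C$ is a plane section of a hypersurface.

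Surfaces are treated in Section \ref{sec:surfaces}. There we differentiate an entire curve with respect to the ground field, which gives a second tangent vector on which to evaluate a pluricanonical form. The theorem is stated and proved in Section \ref{sec:main}. An appendix lists the facts from non-archimedean analysis that we use.

\subsection{Related constructions}
Infinite chains of rational curves as reductions of analytic curves come from the work of Tate and Mumford \cite{Mu}. The description of normal bundles of nodal curves that we use is standard, see \cite{GHS}. The six-nodal plane curves on a general quintic were counted by Vainsencher \cite{Va}. Finite chains covering a nodal rational curve occur in the study of multiple covers in Gromov--Witten theory, see \cite[9.2]{CK} and \cite{BKL}. There the relevant property is their rigidity, which is lost when one end of the chain is removed. Section \ref{sec:surfaces} combines the logarithmic derivative estimate, used for differential forms in \cite{CR}, with differentiation of the ground field, as in Manin's work on the Mordell conjecture \cite{Ma}.

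\section{Walks on nodal curves}\label{sec:walks}

Let $X$ be a smooth projective complex variety of dimension $n=r+1\geq 3$. Let $C\subset X$ be a nodal curve with rational components, $\widetilde C$ its normalization, and $N=N_{C/X}$ its normal bundle, of rank $r$.

\subsection{Normal bundles}
A \emph{branch} is a point $p\in\widetilde C$ over a node. We write $\bar p$ for the other branch at that node, and $N_p=N_{\bar p}$ for the fibre of $N$ there. In \'etale coordinates the ideal of $C$ is $(uv,y_1,\dots,y_{r-1})$. Evaluation on $uv$ defines a non-zero linear form
\[\lambda_p=\lambda_{\bar p}:N_p\to\C,\]
which is canonical up to a scalar. A local section $\sigma$ of $N$ smooths the node to first order if and only if $\lambda_p(\sigma(p))\neq0$.

Let $R$ be a component of $\widetilde C$, and $P$ a set of branches on $R$. Denote by $N_R(P)$ the sheaf of sections $\sigma$ of the pull-back of $N$ to $R$ such that $\lambda_q(\sigma(q))=0$ for all branches $q\in R\setminus P$.

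\begin{lem}\label{lem:normal}
Let $\Gamma$ be a nodal curve, locally of finite type, obtained from copies of components of $\widetilde C$ by gluing some disjoint pairs of the form $p,\bar p$. Let $\varphi:\Gamma\to X$ be the natural map. Then the cotangent complex of $\varphi$ is $N_\varphi^\vee[1]$ for a vector bundle $N_\varphi\subset\varphi^*N$, and
\[\det N_\varphi\cong\omega_\Gamma\otimes\varphi^*\omega_X^{-1}.\]
The pull-back of $N_\varphi$ to a copy $R$ is $N_R(P)$, where $P$ is the set of glued points of $R$.
\end{lem}
\begin{proof}
\'Etale locally, $\varphi$ is the inclusion of $C$ or of one smooth branch of $C$. Both are regular embeddings, which gives the cotangent complex and the adjunction formula. In the first case $N_\varphi=\varphi^*N$. In the second case, let the branch be $v=y_1=\dots=y_{r-1}=0$. A normal field $\sigma$ of the branch sends $uv$ to $u\sigma(v)$. So its normal fields are exactly the sections of $\varphi^*N$ killed by $\lambda_p$.
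\end{proof}

\subsection{Steps, walks and circuits}
\begin{defn}
A \emph{step} is a triple $(R,p,q)$, where $p\neq q$ are branches on a component $R$ of $\widetilde C$, such that $N_R(p,q)$ is a trivial bundle. Its \emph{transfer map} is the isomorphism $N_p\to N_q$ sending $\sigma(p)$ to $\sigma(q)$, for $\sigma\in H^0(N_R(p,q))$.

A \emph{walk} is a finite or infinite sequence of steps $(R_i,p_i,q_i)$, $i\geq0$, with $p_{i+1}=\bar q_i$. A \emph{circuit at $p$} is a finite walk with $p_0=p$ whose last branch $q_i$ is $\bar p$. The composite of its transfer maps is an automorphism of $N_p$, called its \emph{monodromy}.
\end{defn}

Given a walk and $w\in N_{p_0}$, there are unique sections $\sigma_i\in H^0(N_{R_i}(p_i,q_i))$ with
\begin{equation}\label{eq:sigma}
\sigma_0(p_0)=w,\qquad \sigma_{i+1}(p_{i+1})=\sigma_i(q_i).
\end{equation}
The maps $w\mapsto\lambda_{q_i}(\sigma_i(q_i))$ are non-zero linear forms on $N_{p_0}$. We call them the \emph{node forms} of the walk.

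\begin{defn}\label{def:dense}
An infinite walk is \emph{dense} if there is $w\in N_{p_0}$ such that:
\begin{enumerate}
\item $\lambda_{p_0}(w)=0$;
\item no node form vanishes at $w$;
\item for some step $(R,p,q)$, the vectors $\sigma_i(p_i)$ with $(R_i,p_i,q_i)=(R,p,q)$ are Zariski dense in $N_p$.
\end{enumerate}
\end{defn}

\subsection{Dense walks from two circuits}
\begin{defn}\label{def:spreading}
Let $W$ be a finite dimensional complex vector space, $v\in W$ a non-zero vector, and $Q$ a non-constant homogeneous polynomial on $W$. An automorphism $A$ of $W$ is \emph{spreading with respect to $(v,Q)$} if there are a linear form $\mu$ and complex numbers $c_j$ with $|c_j|\to\infty$, such that $A^j/c_j$ converges to the map $w\mapsto\mu(w)v$, and for each $w$ with $Q(w)\neq0$:
\begin{enumerate}
\item $\mu(w)\neq0$;
\item a non-zero linear form vanishes at $A^jw$ for only finitely many $j\geq 0$;
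\item $\{A^jw\}_{j\geq0}$ is a Zariski dense subset of $\{Q=Q(w)\}$.
\end{enumerate}
Here, and in Section \ref{sec:plane}, $\C$ has its usual absolute value.
\end{defn}

\begin{rem}\label{rem:spreading}
We will use two examples, both immediate from the formula for $A^j$.
\begin{enumerate}
\item Let $\dim W=2$, and let $A\neq1$ be unipotent. Then $A^jw=w+j\mu(w)v$ with $\mu(v)=0$. Take $Q=\mu$ and $c_j=j$.
\item Let $A$ be diagonal with eigenvalues $|\alpha_1|>\dots>|\alpha_r|$, whose multiplicative relations are generated by $\alpha_1\cdots\alpha_r=1$. Take $v$ to be the first basis vector, $Q$ the product of the coordinates, and $c_j=\alpha_1^j$.
\end{enumerate}
\end{rem}

\begin{prop}\label{prop:two-circuits}
Let $\fa,\fb$ be circuits at $p$ with monodromies $A,B$, where $A$ is spreading with respect to $(v,Q)$. Call $w\in N_p$ \emph{safe} if $Q(w)\neq0$, and $\psi(A^jw)\neq0$ for all $j\geq0$ and all node forms $\psi$ of $\fa$. Assume that:
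\begin{enumerate}
\item no node form of $\fa$ vanishes at $v$;
\item $\Ker\lambda_p$ contains a safe vector $w_0$;
\item $Q(Bv)\neq0$.
\end{enumerate}
Then $C$ has a dense walk.
\end{prop}
\begin{proof}
Let $w$ be safe. We first show that $BA^lw$ is safe for all large $l$. The vectors $u_l=BA^lw/c_l$ converge to $u=\mu(w)Bv$, and $Q(u)\neq0$. Hence $|Q(BA^lw)|\to\infty$. For a node form $\psi$ of $\fa$, we have
\[\psi(A^ju_l)/c_j\longrightarrow\psi(v)\mu(u)\neq0\qquad\text{as } j,l\to\infty .\]
So there is $j_0$ such that $\psi(A^jBA^lw)\neq0$ for all $j,l\geq j_0$. The finitely many forms $\psi A^jB$ with $j<j_0$ do not vanish at $A^lw$ for large $l$, by Definition \ref{def:spreading}(2). This proves the claim. By the same property, no node form of $\fb$ vanishes at $A^lw$ for large $l$.

Now define $w_{m+1}=BA^{l_m}w_m$ inductively, taking $l_m$ so large that:
\begin{itemize}
\item $w_{m+1}$ is safe, and no node form of $\fb$ vanishes at $A^{l_m}w_m$;
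\item $|Q(w_{m+1})|>|Q(w_m)|$;
\item a polynomial of degree at most $m$ which vanishes at $A^jw_m$ for all $0\leq j<l_m$ vanishes on $\{Q=Q(w_m)\}$.
\end{itemize}
The last condition can be met by Definition \ref{def:spreading}(3), since these polynomials form a finite dimensional space.

The walk $\fa^{l_0}\fb\,\fa^{l_1}\fb\cdots$ with initial vector $w_0$ satisfies (1) and (2) of Definition \ref{def:dense}. It enters the first step of $\fa$ with all the vectors $A^jw_m$, $j<l_m$. A polynomial vanishing at all of them vanishes on infinitely many disjoint hypersurfaces, hence is zero.
\end{proof}

\section{Smoothing an infinite chain}\label{sec:smoothing}

\subsection{The chain of a walk}\label{ss:chain}
Fix a dense walk on $C\subset X$, with sections $\sigma_i$ as in (\ref{eq:sigma}). Take a separate copy of $R_i$ for each $i\geq0$, and glue $q_i$ to $p_{i+1}$. This gives a chain $\Gamma$ with a map $\varphi:\Gamma\to X$. The point $p_0$ is not glued. By Lemma \ref{lem:normal},
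\begin{equation}\label{eq:splitting}
N_\varphi|_{R_0}\cong\sO^{r-1}\oplus\sO(-1),\qquad N_\varphi|_{R_i}\cong\sO^r\quad(i\geq1).
\end{equation}
By Definition \ref{def:dense}(1), the $\sigma_i$ glue to a section $\sigma\in H^0(\Gamma,N_\varphi)$. By Definition \ref{def:dense}(2), it smooths every node of $\Gamma$ to first order.

\begin{lem}\label{lem:vanishing}
For every $\C$-algebra $S$, we have $H^1(\Gamma_S,N_\varphi\otimes S)=0$.
\end{lem}
\begin{proof}
The bundles (\ref{eq:splitting}) have no first cohomology. By the normalization sequence, it suffices to show that the difference map
\[\prod_{i\geq0}H^0(R_i,N_\varphi|_{R_i})\otimes S\longrightarrow\prod_{i\geq0}N_{q_i}\otimes S\]
is surjective. Evaluation at $p_i$ is bijective for $i\geq1$. So we can start with zero on $R_0$ and solve successively on $R_1,R_2,\dots$.
\end{proof}

\subsection{Deformations of the chain}
Fix $t\in K$ with $0<|t|<1$, and put $S_m=\sO_K/t^m$. Choose a coordinate $z_i$ on $R_i$ with $z_i(p_i)=0$ and $z_i(q_i)=\infty$. For a sequence $a=(a_i)_{i\geq0}$ in $t\sO_K$, let $\Gamma(a)$ be the formal scheme glued from
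\[\Spf\sO_K\langle z_0\rangle\qquad\text{and}\qquad\Spf\sO_K\langle z_i',z_{i+1}\rangle/(z_i'z_{i+1}-a_i)\quad(i\geq0)\]
by $z_iz_i'=1$. Its reduction modulo $t$ is $\Gamma_{S_1}$.

\begin{rem}\label{rem:line}
Suppose that all $a_i$ are non-zero. Then $z_{i+1}=a_iz_i$ on the generic fibre of $\Gamma(a)$. This generic fibre is therefore the union of the disc $|z_0|\leq1$ and the annuli
\[|a_0\cdots a_{i-1}|^{-1}\leq|z_0|\leq|a_0\cdots a_i|^{-1}.\]
Since $|a_i|\leq|t|$, it is the whole of $\A^{1,an}$.
\end{rem}

\begin{lem}\label{lem:standard}
Every compatible system of flat deformations $\Gamma_m/S_m$ of $\Gamma_1=\Gamma_{S_1}$ is isomorphic to $\Gamma(a)$ for some $a$.
\end{lem}
\begin{proof}
Suppose that $\Gamma_m$ has been identified with $\Gamma(a)\otimes S_m$. Its flat extensions to $S_{m+1}$ form a torsor under $\Ext^1(\Omega_{\Gamma_1/S_1},\sO)$. The tangent sheaf of $\Gamma$ is the push-forward of the sheaf of vector fields on $\coprod R_i$ vanishing at the glued points. It has no first cohomology, also after tensoring with $S_1$. So the $\Ext$ group injects into the product of the local $\Ext$ groups at the nodes, each of which is $S_1$. Replacing $a_i$ by $a_i+t^mb_i$ changes the $i$-th component by $b_i$. Hence, after changing $a$ modulo $t^{m+1}$, the identification extends to $\Gamma_{m+1}$. Now pass to the limit.
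\end{proof}

\subsection{Construction of the entire curve}
\begin{defn}
A \emph{lift} of $X$ is the generic fibre of a smooth projective $\sO_K$-scheme whose special fibre is $X_k$. In particular $X_K$ is a lift of $X$.
\end{defn}

\begin{prop}\label{prop:criterion}
If a nodal curve $C\subset X$ has a dense walk, then every lift of $X$ contains a Zariski dense entire curve.
\end{prop}
\begin{proof}
Let $\sX/\sO_K$ be the given model. It is of finite presentation, and $k$ is the filtered colimit of the rings $\sO_K/t^2$ for $0<|t|<1$. So we can choose $t$ and an isomorphism $\sX\otimes S_2\cong X\otimes_\C S_2$.

The section $\sigma$ defines a deformation of $(\Gamma,\varphi)$ over $\C[\epsilon]/\epsilon^2$. Substituting $\epsilon=t$ gives a flat curve $\Gamma_2/S_2$ with a map to $\sX$. By Lemma \ref{lem:normal} and \cite[III.2]{Il}, the obstruction to extending a flat curve with a map to $\sX$ from $S_m$ to $S_{m+1}$ lies in $H^1(\Gamma_{S_1},N_\varphi\otimes S_1)$. This group vanishes by Lemma \ref{lem:vanishing}. By Lemma \ref{lem:standard}, we obtain a map
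\[\Phi:\Gamma(a)\to\widehat{\sX}\]
to the $t$-adic completion of $\sX$. Since $\sigma$ smooths every node, $a_i\equiv s_it$ modulo $t^2$ with $s_i\in\C^*$. By Remark \ref{rem:line}, the generic fibre of $\Phi$ is an analytic map $f:\A^{1,an}\to\sX_K^{an}$.

It remains to prove density. Let $(R,p,q)$ be the step in Definition \ref{def:dense}(3). Choose an affine open $U\subset X$ such that $R^\circ=U\cap C$ is a non-empty smooth open subset of the image of $R$, and is the zero fibre of a smooth map $y=(y_1,\dots,y_r):U\to\A^r$. Let $\Spf\sA\subset\widehat{\sX}$ be the corresponding open set, and lift the $y_j$ from $\sA/t^2$ to $\sA$. Put
\[\sA'=\sA\langle Y_1,\dots,Y_r\rangle/(y_j-tY_j).\]
This is the base change of a smooth map along $Y\mapsto tY$. So $\sA'$ is flat over $\sO_K$, and
\[\sA'/t=\sO(R^\circ\times\A^r)\otimes_\C S_1.\]
Its generic fibre is a non-empty affinoid domain $V\subset\sX_K^{an}$. Here $R^\circ\times\A^r$ is the total space of $N|_{R^\circ}$. If the $i$-th step is $(R,p,q)$, then over the copy of $R^\circ$ in $R_i$ the map $\Phi$ factors through $\Spf\sA'$. By the choice of $\Gamma_2$, this factorization reduces modulo $t$ to the graph of $\sigma_i$. These graphs are Zariski dense in $R^\circ\times\A^r$, by Definition \ref{def:dense}(3) and the triviality of $N_R(p,q)$.

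Suppose that the image of $f$ lies in a proper closed subset $Z\subset\sX_K$. Since $\dim Z<\dim V$, a non-zero $G\in\sA'[1/t]$ vanishes on $Z\cap V$. A lift of a $\C$-basis of $\sO(R^\circ\times\A^r)$ is an orthonormal basis of $\sA'[1/t]$. So after scaling, $G$ lies in $\sA'$ and has non-zero reduction on $(R^\circ\times\A^r)_k$. This reduction vanishes on all the graphs above, a contradiction.
\end{proof}

\section{Plane sections of Calabi--Yau hypersurfaces}\label{sec:plane}

\subsection{The normal bundle of a plane section}\label{ss:plane}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d=n+2=r+3$. Choose coordinates $x_0,x_1,x_2,u_1,\dots,u_r$, and write its equation as
\[F(x)+\sum_{j=1}^r u_jG_j(x)+H(x,u),\qquad H\in(u_1,\dots,u_r)^2.\]
Suppose that the plane section $C=\{u=0,\ F=0\}$ is nodal. It is cut out in $X$ by the $u_j$, so $N=\sO_C(1)^r$. A local section $\sigma=(\sigma^1,\dots,\sigma^r)$ deforms the equation $F$ to $F+\epsilon\sum\sigma^jG_j$. Hence at a node $e$, the form $\lambda$ is given up to a scalar by the covector
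\[(G_1(e),\dots,G_r(e)).\]

\begin{lem}\label{lem:prescribe}
Let $C$ be an irreducible plane quintic with six nodes, or a union of $d$ lines with no three concurrent. Every choice of non-zero covectors at the nodes of $C$ comes from a smooth $X$.
\end{lem}
\begin{proof}
In the first case no three nodes are collinear, by B\'ezout's theorem. So any five nodes lie on three lines that miss the sixth. In the second case, the $d-2$ lines missing a given node contain all the others. Thus the values of the $G_j$ at the nodes can be prescribed. If the covectors are non-zero, then $X$ is smooth along $C$. For general $H$ it is smooth elsewhere, by Bertini's theorem.
\end{proof}

\subsection{Six-nodal plane quintics}
Let $n=3$, and let $C$ be irreducible with six nodes $e_1,\dots,e_6$. Then $R=\widetilde C\cong\PP^1$. Let $p,\bar p$ be the branches at $e_1$, and $q,\bar q$ those at $e_2$. For two distinct branches $y,z$, the bundle $N_R(y,z)$ has rank two and degree zero. Consider the following conditions:
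\begin{enumerate}
\item[(Q1)] $H^0(N_R(\emptyset))=0$;
\item[(Q2)] $(R,y,z)$ is a step for all distinct $y,z\in\{p,\bar p,q,\bar q\}$.
\end{enumerate}
Under (Q2), the steps $(R,p,\bar p)$ and $(R,q,\bar q)$ are circuits. Let $A_1$ and $A_2$ be their monodromies.

\begin{lem}\label{lem:unipotent}
Assume \textup{(Q1)} and \textup{(Q2)}. Then $A_i$ is unipotent, and it fixes a vector $v_i$ with $\lambda(v_i)\neq0$.
\end{lem}
\begin{proof}
Pairs of linear forms give a six-dimensional space of sections of $N$. So a non-zero such section $\sigma$ is killed by $\lambda$ at the five nodes other than $e_i$. Its value $v_i$ at $e_i$ is fixed by $A_i$, and $\lambda(v_i)\neq0$ by (Q1).

Let $\Gamma$ be obtained from $R$ by gluing the two branches at $e_i$. It has arithmetic genus one, so $\omega_\Gamma$ is trivial. As $\omega_X$ is trivial, Lemma \ref{lem:normal} gives $\det A_i=1$.
\end{proof}

We add two further conditions:
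\begin{enumerate}
\item[(Q3)] $A_1\neq1$ and $A_2\neq1$, so that $\C v_i$ is the fixed line of $A_i$;
\item[(Q4)] for $y\in\{p,\bar p\}$ and $z\in\{q,\bar q\}$, the transfer map of $(R,y,z)$ does not send $\C v_1$ to $\C v_2$.
\end{enumerate}

\begin{lem}\label{lem:quintic-walk}
If \textup{(Q1)--(Q4)} hold, then $C$ has a dense walk.
\end{lem}
\begin{proof}
Write $A_iw=w+\mu_i(w)v_i$, where $\Ker\mu_i=\C v_i$. We apply Proposition \ref{prop:two-circuits} to $\fa=(R,p,\bar p)$, using Remark \ref{rem:spreading}(1). The only node form of $\fa$ is $\lambda_pA_1$, and it does not vanish at $v_1$. If $w_0$ spans $\Ker\lambda_p$, then $\mu_1(w_0)\neq0$, and
\[\lambda_p(A_1^{j+1}w_0)=(j+1)\mu_1(w_0)\lambda_p(v_1)\neq0.\]
So $w_0$ is safe.

Let $T$ and $T'$ be the transfer maps of $(R,p,\bar q)$ and $(R,q,\bar p)$. Let $\fb$ consist of $(R,p,\bar q)$, then $j$ copies of $(R,q,\bar q)$, then $(R,q,\bar p)$. Its monodromy is $B=T'A_2^jT$, and
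\[\mu_1(Bv_1)=\mu_1(T'Tv_1)+j\,\mu_2(Tv_1)\,\mu_1(T'v_2).\]
The coefficient of $j$ is non-zero by (Q4). So $\mu_1(Bv_1)\neq0$ for $j=0$ or $j=1$.
\end{proof}

\begin{lem}\label{lem:example}
There is a smooth quintic threefold with a six-nodal irreducible plane section satisfying \textup{(Q1)--(Q4)}.
\end{lem}
\begin{proof}
Take any irreducible plane quintic $C$ with six nodes. The conics through $e_3,\dots,e_6$ cut out on $R$, besides the eight branches, a pencil of divisors of degree two. At most two members of such a pencil are non-reduced, while three of the conics are pairs of lines. So after renumbering, the line $\Lambda_1=0$ through $e_3,e_4$ and the line $\Lambda_2=0$ through $e_5,e_6$ have distinct residual points on $R$. Choose a coordinate $h$ on $R$ in which these points are $\infty$ and $0$ respectively. Neither line contains $e_1$ or $e_2$, so we may regard $p,\bar p,q,\bar q$ as non-zero complex numbers.

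We now choose the covectors, using Lemma \ref{lem:prescribe}. Take $(1,0)$ at $e_3,e_4$, and $(0,1)$ at $e_5,e_6$. Then the sections of $N_R(p,\bar p,q,\bar q)$ are the pairs $(\Lambda_1f,\Lambda_2g)$ with
\[f=\alpha+\beta h,\qquad g=\gamma+\delta/h.\]
We use $(f,g)$ as coordinates on the fibres of $N$ at $e_1$ and $e_2$. Take $\lambda=f-ag$ at $e_1$, and $\lambda=f-g$ at $e_2$, for a general $a\in\C$.

Let $y_1\neq y_2$ and $z_1\neq z_2$ belong to $\{p,\bar p,q,\bar q\}$. We claim that
\begin{equation}\label{eq:claim}
f=g\text{ at }y_1,y_2\quad\text{and}\quad f=ag\text{ at }z_1,z_2\qquad\Longrightarrow\qquad f=g=0.
\end{equation}
Indeed, the hypothesis gives
\[h(f-g)=\beta(h-y_1)(h-y_2),\qquad h(f-ag)=\beta(h-z_1)(h-z_2).\]
Comparing constant terms, $\beta(ay_1y_2-z_1z_2)=0$. As $a$ is general, $\beta=0$. Then $f=g=ag$, and the claim follows.

Condition (Q1) is (\ref{eq:claim}) for the pairs $\{q,\bar q\}$ and $\{p,\bar p\}$.

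For (Q2), it suffices to show that a section of $N_R(y,z)$ vanishing at $y$ is zero. If $y$ lies over $e_1$ and $z$ over $e_2$, apply (\ref{eq:claim}) to $\{y,\bar z\}$ and $\{y,\bar y\}$. If both lie over $e_1$, the quadratic polynomial $h(f-g)$ vanishes at $y,q,\bar q$. Then $f=g$ is constant, hence zero. If both lie over $e_2$, argue in the same way with $f-ag$.

A fixed vector of $A_i$ comes from a section with equal values at the two branches of $e_i$. This forces $\beta=\delta=0$. So the fixed spaces of $A_1$ and $A_2$ are the lines spanned by $(1,1)$ and $(a,1)$, which proves (Q3).

If (Q4) failed, a non-zero section would satisfy $f=g$ at $y,\bar z$ and $f=ag$ at $\bar y,z$. This contradicts (\ref{eq:claim}).
\end{proof}

\begin{prop}\label{prop:quintic}
Every quintic threefold in a dense Zariski open subset of $\PP^{125}$ contains a nodal curve with a dense walk.
\end{prop}
\begin{proof}
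Let $I$ parametrize smooth quintics $X$, together with an irreducible six-nodal plane section and branches $p,q$ at two different nodes. Planes in $\PP^4$ depend on six parameters, and rational nodal quintics have pure codimension six among plane quintics. So $I$ has pure dimension $125$.

Conditions (Q1) and (Q2) are open on $I$. Where they hold, the $A_i$ vary algebraically and are unipotent, so (Q3) is open. Where (Q3) also holds, the fixed lines vary algebraically, so (Q4) is open. By Lemma \ref{lem:example}, these conditions define a non-empty open set $I^\circ$.

On $I^\circ$ the immersion $R\to X$ is rigid, because its normal bundle is $N_R(\emptyset)$. A family of nodal curves with a constant number of nodes has a simultaneous normalization. Hence $I^\circ\to\PP^{125}$ is quasi-finite, and its image contains a dense open set. Now apply Lemma \ref{lem:quintic-walk}.
\end{proof}

\subsection{Unions of lines}
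\begin{prop}\label{prop:lines}
For every $n\geq3$, some smooth hypersurface of degree $n+2$ in $\PP^{n+1}$ contains a nodal curve with a dense walk.
\end{prop}
\begin{proof}
Let $C$ be a union of $d=r+3$ lines $L_j=\{\Lambda_j=0\}$ in the plane, with no three concurrent. Choose a vector $e_{ij}\in\C^3$ over each node $L_i\cap L_j$. This identifies the fibre of $N$ there with $\C^r$. By Lemma \ref{lem:prescribe}, we are free to choose the non-zero covectors $\ell_{ij}=\ell_{ji}$ at the nodes.

Consider the passage along $L_i$ from $e_{ia}$ to $e_{ib}$. Suppose that the $r$ covectors $\ell_{ij}$ with $j\neq i,a,b$ form a basis. Then the associated bundle is $\bigoplus_j\sO(1)(-e_{ij})$, which is trivial, so we have a step. Its transfer map $T$ is determined by
\begin{equation}\label{eq:transfer}
\ell_{ij}\circ T=\frac{\Lambda_j(e_{ib})}{\Lambda_j(e_{ia})}\,\ell_{ij},\qquad j\neq i,a,b.
\end{equation}
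These $r$ eigenvalues are distinct, since the $\Lambda_j$ are pairwise non-proportional on $L_i$.

Let $p$ be the branch of $L_1$ at $e_{12}$. We use the two triangles
\[\fa:\ e_{12}\to e_{13}\to e_{23}\to e_{12},\qquad \fb:\ e_{12}\to e_{14}\to e_{24}\to e_{12}.\]
Write their monodromies as $A=T_2T_3T_1$ and $B=T_2'T_4'T_1'$, where the subscript indicates the line. We choose the covectors in three stages.

\emph{The covectors $\ell_{ij}$ with $i\leq3<j$.} These determine $T_1,T_2,T_3$, which range independently over three regular semisimple conjugacy classes. By (\ref{eq:transfer}), $\det A=1$. After translation to the identity, the image of the differential of $(T_3,T_1)\mapsto T_3T_1$ is the orthogonal complement, for the trace form, of the common centralizer of $T_3$ and $T_1$. For a general pair this centralizer consists of scalars. So $A$ ranges over a dense constructible subset of $SL_r$. We may therefore arrange that $A$ is as in Remark \ref{rem:spreading}(2) in some basis, and that $\ell_{34}$ does not vanish on the line
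\[\kappa=\bigcap_{j\geq5}\Ker\ell_{1j}.\]
Let $v$ and $Q$ be as in that remark.

\emph{The covectors $\ell_{12},\ell_{13},\ell_{23}$.} These do not affect $A$, and we choose them very general. The node forms of $\fa$ are $\ell_{13}T_1$, $\ell_{23}T_3T_1$ and $\ell_{12}A$, and none vanishes at $v$. No form $\psi A^j$, with $\psi$ a node form and $j\geq0$, is proportional to $\ell_{12}$. Neither is any linear factor of $Q$. So a very general vector of $\Ker\ell_{12}$ is safe.

The maps $T_1'$ and $T_2'$ are now defined. We claim that $w=T_1'v$ satisfies $\ell_{34}(w)\neq0$. Let $b_3,b_5,\dots,b_d$ be the eigenvalues of $T_1'$. Then $w$ is determined by
\[\ell_{1j}(w)=b_j\ell_{1j}(v)\quad(j\geq5),\qquad\ell_{13}(w-b_3v)=0.\]
If $v\in\kappa$, then $w=b_3v$ and the claim holds. Otherwise the first set of equations defines an affine line parallel to $\kappa$ which misses $b_3v$. As $\ell_{13}$ is general, $w$ is a general point of that line, and the claim holds again.

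\emph{The covectors $\ell_{4j}$ with $j\geq5$.} These affect only $T_4'$. Let $b$ be its eigenvalue on $\ell_{34}$. The vector $T_4'w-bw$ lies in $\Ker\ell_{34}$, and it is non-zero if $\ell_{45}(w)\neq0$. Changing the $\ell_{4j}$, we may conjugate $T_4'$ by any automorphism fixing $w$ and $\ell_{34}$. So $T_4'w-bw$ can be any non-zero vector of $\Ker\ell_{34}$. Thus $T_4'w$ ranges over a dense subset of an affine hyperplane missing the origin. The homogeneous polynomial $Q\circ T_2'$ does not vanish identically there, so we can arrange that $Q(Bv)\neq0$.

The remaining covectors are arbitrary. Proposition \ref{prop:two-circuits} now applies.
\end{proof}

\section{The obstruction in dimension two}\label{sec:surfaces}

\subsection{Two derivations}\label{ss:derivations}
Zariski density of an entire curve means that certain power series are linearly independent, and this is preserved by extension of $K$. By Section \ref{ss:hahn}, we may therefore assume in this section that $K=k((t^G))$ is a Hahn series field, where $G\subset\mathbb{R}\subset\C\subset k$. Define
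\[\delta\Big(\sum a_\gamma t^\gamma\Big)=\sum\gamma a_\gamma t^\gamma.\]
This is a $k$-derivation of $K$ with $|\delta a|\leq|a|$. Moreover $|\delta a|<1$ if $|a|\leq1$.

Let $\sM$ be the field of meromorphic functions on $\A^{1,an}$, with coordinate $\zeta$. Let $\delta$ act on the coefficients of power series, and put $\theta=\zeta\,d/d\zeta$. Both extend to $k$-derivations of $\sM$. For $h\in\sM$ and every Gauss norm $|\cdot|_\rho$, we have
\begin{equation}\label{eq:estimates}
|\delta h|_\rho\leq|h|_\rho,\qquad|\theta h|_\rho\leq|h|_\rho,\qquad|\delta h|_1<1\ \text{ if }|h|_1=1.
\end{equation}
These are clear for entire functions, and follow for quotients by taking logarithmic derivatives.

\begin{lem}\label{lem:disc}
Let $x\in\sM$ be non-constant. After applying a complex M\"obius transformation to $x$ and an affine change of $\zeta$, we have $|x|_1=1$, and the reduction of $x$ in $k(\zeta)$ is non-constant.
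\end{lem}
\begin{proof}
The function $x$ omits at most one value, so we may assume that it takes the values $0,1,\infty$. Write $x=g/h$, where $g,h$ are entire without common zeros. Fix a closed disc containing a zero of each of $g,h,g-h$. Among the finitely many zeros in it, choose two belonging to different functions at minimal distance. Normalize $\zeta$ so that they are $0$ and $1$.

Scale each of $g,h,g-h$ to have norm one on the unit disc, and reduce. The three polynomials obtained are pairwise coprime by minimality, and at least two are non-constant. If one of $|g|_1,|h|_1,|g-h|_1$ were smaller than the others, then two of the polynomials would be proportional, hence both constant. So the three norms are equal, and the lemma follows.
\end{proof}

\subsection{Pluricanonical forms}
\begin{prop}\label{prop:surface}
Let $X$ be a smooth projective complex curve or surface. If $X_K$ contains a Zariski dense entire curve, then $X$ has no non-zero pluricanonical form.
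\end{prop}
\begin{proof}
Suppose first that $X$ is a surface. The entire curve gives an embedding $k(X)\subset\sM$. By Lemma \ref{lem:disc}, we may choose $\zeta$ and $x\in k(X)$ so that $|x|_1=1$ and $x$ has non-constant reduction. We define $\delta$ and $\theta$ using this coordinate. Then $|\theta x|_1=1$, since $k$ has characteristic zero, and $|\delta x|_1<1$.

The residue field of $|\cdot|_1$ is $k(\zeta)$, while $k(X)$ has transcendence degree two. So $|\cdot|_1$ is non-trivial on $k(X)$, and some $y\in k(X)$ has the form $t^\gamma y_0$ with $\gamma\neq0$ and $|y_0|_1=1$. By (\ref{eq:estimates}), $\delta y/y=\gamma+\delta y_0/y_0$ has norm one, and $|\theta y/y|_1\leq1$. Therefore
\begin{equation}\label{eq:wronskian}
\delta x\,\theta y-\delta y\,\theta x\neq0.
\end{equation}

Let $\omega\in H^0(X,\omega_X^{\otimes m})$ be non-zero, with $m\geq1$. We view $\delta$ and $\theta$ as tangent vectors at the $\sM$-point of $X_k$, and put
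\[W=\omega\big((\delta\wedge\theta)^{\otimes m}\big)\in\sM.\]
By (\ref{eq:wronskian}), $W\neq0$.

Let $V\subset\sM$ be a valuation ring containing $k$ and stable under $\delta$ and $\theta$. As $X$ is proper, $V$ dominates a local ring of $X_k$. Writing $\omega$ in \'etale coordinates there shows that $W\in V$. By (\ref{eq:estimates}) this applies to all Gauss norms, so $|W|_\rho\leq1$ for every $\rho$. It also applies to the ring of functions regular at a given point of $K$, so $W$ is entire. Hence $W$ is constant. The same argument at $\zeta=0$, with $d/d\zeta$ in place of $\theta$, shows that $W/\zeta^m$ is regular there. Thus $W=0$, a contradiction.

If $X$ is a curve, apply the last paragraph to $W=\omega(\theta^{\otimes m})$, which is non-zero because the entire curve is non-constant.
\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{Statement}
\begin{thm}\label{thm:main}
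\begin{enumerate}
\item There is a dense Zariski open set of smooth complex quintic threefolds $X$, independent of $K$, such that $X_K$ and every other lift of $X$ contain a Zariski dense entire curve.
\item For every $n\geq3$, there is a smooth complex hypersurface $X\subset\PP^{n+1}$ of degree $n+2$ such that $X_K$ and every other lift of $X$ contain a Zariski dense entire curve.
\item If $X$ is a smooth projective complex surface and $X_K$ contains a Zariski dense entire curve, then $X$ is rational.
\end{enumerate}
In particular, Problem \ref{pr:main} has a positive answer in dimension $n$ if and only if $n\leq2$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:main}}
Part (1) follows from Propositions \ref{prop:quintic} and \ref{prop:criterion}, and part (2) from Propositions \ref{prop:lines} and \ref{prop:criterion}. These hypersurfaces have trivial canonical bundle, so their Kodaira dimension is zero.

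In part (3), all plurigenera of $X$ vanish by Proposition \ref{prop:surface}. By the classification of surfaces, $X$ is birational to $B\times\PP^1$ for a smooth projective curve $B$. If $B$ had positive genus, the projection $X\to B$ would be a morphism, and it would give a dense entire curve in $B_K$. This contradicts Proposition \ref{prop:surface}. Hence $X$ is rational. The last assertion follows from (2) and Proposition \ref{prop:surface}. \qed

\appendix
\section{Background from non-archimedean analysis}

\subsection{Entire and meromorphic functions}
We refer to \cite{HY} for the following facts. An entire function is a series $g=\sum a_j\zeta^j$ with $|a_j|\rho^j\to0$ for every $\rho>0$. The Gauss norms $|g|_\rho=\max_j|a_j|\rho^j$ are multiplicative, and extend to meromorphic functions. If $|g|_\rho$ is bounded, then $g$ is constant.

A non-zero entire function has finitely many zeros in each closed disc, and it is constant if it has no zeros. If $|g|_1=1$, the roots of its reduction in $k[\zeta]$ are the reductions of its zeros in the unit disc. Every meromorphic function is a quotient of two entire functions without common zeros. Consequently a meromorphic function without poles is entire, and a non-constant one omits at most one value of $\PP^1(K)$.

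\subsection{Generic fibres}
A $t$-adic formal scheme, flat and locally of finite presentation over $\sO_K$, has a rigid analytic generic fibre, and this construction is functorial. For a projective $\sO_K$-scheme $\sX$, the generic fibre of $\widehat{\sX}$ is $\sX_K^{an}$. See \cite{Bo}.

\subsection{Hahn series}\label{ss:hahn}
Let $G\subset\mathbb{R}$ be the value group of $K$, written additively. Since $K$ is algebraically closed of residue characteristic zero, a maximal subfield of $\sO_K$ containing $\C$ maps isomorphically onto $k$. The valuation has a multiplicative section $\gamma\mapsto t^\gamma$, because $\sO_K^*$ is divisible. Then $K$ is an immediate extension of $k(t^G)$. Kaplansky's theorem \cite{Ka} says that in residue characteristic zero a maximal immediate extension is unique up to isomorphism. Hence $K$ embeds isometrically, over $k(t^G)$, in the Hahn series field $k((t^G))$, which is complete and algebraically closed.

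\end{document}
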